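# A Sharp Threshold at Three for Online Metric Matching with Recourse

Claude

*Autonomous unpublished manuscript*

## Abstract

We study online minimum-cost matching in an arbitrary metric space when earlier clients may be reassigned. Previous constant-competitive algorithms with few reassignments are confined to the line. For general metrics with $n$ servers, the best published guarantee is a competitive ratio of $O(\log n)$ with $O(\log n)$ reassignments per arrival.

We give a randomized algorithm that works in every metric, is $(3+o(1))$-competitive, and makes $O((\log\log n)^{10})$ amortized reassignments. We also prove that every randomized $(3-\varepsilon)$-competitive algorithm needs $\Omega(\varepsilon^3\sqrt{\log n})$ amortized reassignments. So for every reassignment budget between $C(\log\log n)^{10}$ and $o(\sqrt{\log n})$, where $C$ is an absolute constant, the optimal asymptotic competitive ratio is exactly $3$. The algorithm follows a near-optimal random matching that remains useful for long periods as the clients accumulate.

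## 1 Introduction

Assigning arriving demand to nearby supply is a basic task in online optimization. In *online metric matching* [KP93, KMV94], $n$ servers lie in a metric space, clients arrive one at a time, and each client must receive its own server. The objective is the total distance between matched pairs. If assignments are permanent, even randomized algorithms lose a factor $\Omega(\log n)$ against the optimum [MNP06].

In many applications assignments are not permanent. A video stream can move to another machine, at the price of a short disruption. This motivates matching with *recourse* [GKS20, MN20], where one seeks both a small competitive ratio and few reassignments. Recomputing the optimum after every arrival does not achieve this, since one arrival may change the server of every client.

On the line, recourse is known to help a great deal. Gupta, Krishnaswamy and Sandeep [GKS20] obtain ratio $3$ with $O(\log n)$ amortized recourse, and Harada [Har26] obtains ratio $3+\varepsilon$ with $O(\varepsilon^{-3}\sqrt{\log n})$. Both arguments rely on the geometry of intervals. In general metrics, the algorithm of [GKS20] has logarithmic recourse and also a logarithmic ratio. This leaves open whether a constant ratio is compatible with small recourse beyond the line and, if so, which constant is attainable. We answer both questions.

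### 1.1 Our contribution

**Our results.** We give an algorithm and a lower bound that meet at ratio $3$.

- Our first result (Theorem 5.3) is a randomized algorithm for arbitrary metrics whose cost never exceeds $3+O(1/\log\log n)$ times the current optimum. Its expected amortized recourse is $O((\log\log n)^{10})$. Even on the line, this is exponentially less recourse than in [Har26], although that algorithm is deterministic.
- Our second result (Theorem 6.1) shows that any ratio below $3$ by a fixed amount requires amortized recourse $\Omega(\sqrt{\log n})$, even with randomization.

Both results concern an oblivious adversary. They locate the threshold, but do not determine the exact growth of the recourse on either side of it. We make no claim about running time.

**Our techniques.** Seeking a stable benchmark is an idea of Lykouris, Syrgkanis and Tardos [LST16], developed for repeated games with a changing population. Since the optimum reacts too strongly to one new participant, they replace it with a near-optimal *stable* solution. They cut time into periods on which that solution is fixed, and apply a guarantee for the static problem on each period. Their stable solutions come from differential privacy, or from a greedy rule whose changes are counted by a potential.

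Our algorithm has a similar structure. We hold a near-optimal random matching fixed, and give its free servers to an ordinary online algorithm without recourse. Stability means that the free servers can absorb future clients cheaply until a bounded, monotone potential has risen noticeably. This limits the number of periods (Section 3).

To construct such a matching, we reward it for leaving free servers near its edges (Section 4). The reward is defined through prices that change by a factor of at most $e^{d/r}$ over distance $d$, which is the metric form of the differential privacy condition [CABP13]. The loss in our stability bound is polylogarithmic in the range of relevant distances and does not depend on the dimension of the metric.

We then use stability twice (Section 5). First we truncate distances so that their relevant range is polylogarithmic in $n$. This gives a near-optimal matching with $\mathrm{poly}(\log\log n)$ recourse that leaves very few clients far from their servers. Second, we serve those few clients, whom we can afford to move often. The first layer costs about $\mathrm{OPT}$ and the second about $2\,\mathrm{OPT}$.

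The lower bound (Section 6) shows that this factor of two for the second layer is unavoidable. It uses a product of lattice simplices, in which successively smaller groups of arrivals each shift almost the entire optimal matching in a new random direction.

### 1.2 Related work

**Matching without recourse.** The optimal deterministic ratio is $2n-1$ [KP93, KMV94], and randomization gives $O(\log^2 n)$ [BBGN14]. On the line there is a lower bound of $\Omega(\sqrt{\log n})$ [PS21]. Our lower bound shares with that one the use of geometrically shrinking rounds.

**Matching with recourse.** Besides the results above, Megow and Nölke [MN20] give a constant ratio on the line with logarithmic recourse. Harada [Har26] also reports a recent $(1+\varepsilon)$-competitive algorithm for the line with $O(\varepsilon^{-4}\log n)$ recourse. The constant $3$ is familiar from problems with just two stages of arrivals [KP93, MSV19], and our two layers incur it for the same reason. For unweighted matching, Bernstein, Holm and Rotenberg [BHR19] bound recourse using a balanced fractional solution and an expansion argument. One step of our stability proof is an expansion argument of that kind.

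**Regularization.** Regularized fractional matchings that are recomputed only after a potential has moved appear in decremental matching [JJST22, CST25]. Our regularizer is a variant of relative entropy with Lipschitz test functions, a type of divergence studied by Dupuis and Mao [DM19].

## 2 Preliminaries

### 2.1 Model

A set $S$ of at most $n$ servers in a metric space with distance $d$ is known in advance. At most $|S|$ clients arrive, one at a time, according to a sequence fixed beforehand. Points may share a location. A *matching* assigns every current client a distinct server, and its cost is its total length. We write $\mathrm{OPT}(C,S')$ for the minimum cost of matching clients $C$ into servers $S'$. We abbreviate this to $\mathrm{OPT}(C)$ when $S'=S$, and to $\mathrm{OPT}_t$ for the first $t$ clients.

An algorithm is $\rho$-*competitive* if its expected cost at every time $t$ is at most $\rho\,\mathrm{OPT}_t$. It has *amortized recourse* $R$ if, for every $t$, it makes at most $Rt$ reassignments in expectation during the first $t$ arrivals.

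**Anchored clients.** In auxiliary instances, a client may come with an *anchor*, which is a server at its own location. Different clients have different anchors. A matching, integral or fractional, is *anchored* if it assigns each such client to its anchor. Some optimal matching is always anchored (Appendix A).

**Basic notation.** Logarithms are in base two, and $n$ exceeds a sufficiently large absolute constant. For a client set $W$, let $N_\rho(W)$ be the set of servers within distance $\rho$ of a client in $W$. For a function $f$, write $f(A)=\sum_{a\in A}f(a)$. The truncation $d\wedge\tau=\min\{d,\tau\}$ is again a metric.

### 2.2 Background from online matching and rounding

We use three published results. Appendix A explains how the first and third follow from their usual statements.

**Proposition 2.1 (matching without recourse [BBGN14]).** *For some $\beta=\Theta(\log^2 n)$, there is a randomized online algorithm without recourse whose expected cost is at most $\beta\,\mathrm{OPT}$ on every instance with at most $n$ servers.*

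**Proposition 2.2 (nested optima [KP93, KMV94]; see [GKS20, Section 3]).** *Optimal matchings for successive prefixes can be chosen online so that their server sets satisfy $S_1\subset S_2\subset\cdots$. For $s<t$, clients $s+1,\dots,t$ can be matched to $S_t\setminus S_s$ at cost at most $\mathrm{OPT}_s+\mathrm{OPT}_t$.*

**Proposition 2.3 (dependent rounding [GKPS06]).** *Let $x$ be a fractional matching of all clients, with slack $\sigma(s)=1-\sum_c x_{cs}$. There is a random matching $M$ with $\Pr[cs\in M]=x_{cs}$ whose set $F$ of free servers has the following property. For any weights $a_s\in[0,1]$ and $\mu=\sum_s a_s\sigma(s)$,*
$$\Pr\Big[\sum_{s\in F}a_s<\mu/2\Big]\le e^{-\mu/8}.$$

## 3 Few Reassignments via Stable Benchmarks

This section reduces the design of algorithms with few reassignments to the existence of stable, near-optimal matchings. Throughout Sections 3 and 4, the metric has diameter at most $\Delta$ and there are at most $m$ clients.

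**Definition 3.1 ($K$-stable benchmark).** A $K$-stable benchmark gives each client set $C$ a number $\Psi(C)$ and a random anchored matching $M(C)$, with free servers $F(C)$, such that:

(a) $\Psi$ does not decrease when clients are added, and
$$\mathbb E\,\mathrm{cost}(M(C))\le\Psi(C)\le(1+1/K)\,\mathrm{OPT}(C).$$

(b) For every fixed set $Z$ of further clients,
$$\mathbb E\,\mathrm{OPT}(Z,F(C))\le c_0K^8\big(\Psi(C\cup Z)-\Psi(C)+m\Delta2^{-K}\big),$$
where $c_0$ is an absolute constant.

Section 4 constructs such a benchmark for every integer $K\ge3$.

Our subroutines may *quit*, meaning that they decline the arriving client and stop. A subroutine is $B$-*reliable* if it quits with probability at most $1/4$ on every fixed input with optimum at most $B$.

**The algorithm $\mathrm{Phased}(B,B',K;\mathcal A)$.** The algorithm starts with a possibly empty set of clients. It quits as soon as the optimum of its instance exceeds $B$. Until then, it works in phases.

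1. Let $C$ be the current client set. Draw $M(C)$ conditioned on $\mathrm{cost}(M(C))\le\mathrm{OPT}(C)+4B/K$, and adopt this matching.
2. Start a fresh copy of $\mathcal A$ on the servers $F(C)$. Pass it the subsequent arrivals, ignoring their anchors.
3. When that copy quits, add the declined client to the current set and begin a new phase.

**Theorem 3.2 (few phases from stability).** *Let $B'\le B$, let $K$ exceed a sufficiently large absolute constant, and suppose $2^{K/2}\ge m\Delta/B'$. Suppose $\mathcal A$ is $B'$-reliable and its cost never exceeds $a$. On every fixed input with optimum at most $B$, the algorithm $\mathrm{Phased}(B,B',K;\mathcal A)$ never quits, and its cost at time $t$ is at most*
$$\mathrm{OPT}_t+4B/K+a.$$
*Its expected number of phases is $O(K^8B/B')$.*

*Proof.* The cost bound follows from the construction and the monotonicity of the optimum. The variable $\mathrm{cost}(M(C))-\mathrm{OPT}(C)$ is nonnegative and has mean at most $B/K$. So the event in step 1 has probability at least $3/4$.

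Set $\theta=B'/(32c_0K^8)$. Since $K$ is large, $m\Delta2^{-K}\le B'2^{-K/2}\le\theta$. Condition on the history up to the start of a phase with client set $C$. Let $Z$ be the longest run of subsequent arrivals for which $\Psi(C\cup Z)\le\Psi(C)+\theta$. This set is fixed before the matching is drawn.

By Definition 3.1(b), $\mathbb E\,\mathrm{OPT}(Z,F(C))\le B'/16$. After the conditioning in step 1, this expectation is at most $B'/12$. Hence $\mathcal A$ serves all of $Z$ with probability at least $1-1/12-1/4=2/3$. Call the phase *long* in this case.

After a long phase, either the input has ended or the next phase starts with $\Psi$ larger by more than $\theta$. As $0\le\Psi\le2B$, there are at most $2B/\theta+1$ long phases. Each phase is long with conditional probability at least $2/3$, so the expected number of phases is at most $\frac32(2B/\theta+1)$. ∎

## 4 Stable Benchmarks via Smooth Prices

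### 4.1 A regularized matching problem

We use the $K$ scales $\mathcal R=\{\Delta2^{-i}:0\le i<K\}$. A *price system* $\varphi$ consists of one function $\varphi_r:S\to[-K,0]$ for each $r\in\mathcal R$, satisfying
$$|\varphi_r(s)-\varphi_r(s')|\le d(s,s')/r.$$

For an anchored fractional matching $x$ of $C$, let
$$\ell_x(s)=\sum_c x_{cs}\,d(c,s),\qquad \sigma_x(s)=1-\sum_c x_{cs}$$
be the length entering $s$ and the slack of $s$. Define
$$L(x,\varphi)=\mathrm{cost}(x)+\frac1{K^3}\sum_{r\in\mathcal R}\sum_{s\in S}\Big[\ell_x(s)\big(\varphi_r(s)+K\big)-\sigma_x(s)\,r\big(e^{\varphi_r(s)}-e^{-K}\big)\Big],$$
and let $\Psi(C)=\min_x\max_\varphi L(x,\varphi)$. Informally, an edge pays a small surcharge unless there is plenty of slack near it.

The function $L$ is affine in $x$ and continuous and concave in $\varphi$, and both range over compact convex sets. Fix a saddle point $(x,\varphi)$, and obtain $M(C)$ by rounding $x$ with Proposition 2.3.

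### 4.2 Stability via smooth prices

**Lemma 4.1 (stable benchmarks exist).** *For every integer $K\ge3$, the pair $(\Psi,M)$ is a $K$-stable benchmark.*

Fix $C$ and $Z$. Write $M=M(C)$, $F=F(C)$ and $\sigma=\sigma_x$, and put
$$\delta=\Psi(C\cup Z)-\Psi(C),\qquad G=\delta+m\Delta2^{-K}.$$

The proof uses three auxiliary lemmas. The first gives each new client a path to a free server, and shows that a long path either is expensive or passes through long portions of $M$ near its start.

With $\varphi$ fixed, define
$$g(s)=1+K^{-3}\sum_r(\varphi_r(s)+K),\qquad \pi(s)=K^{-3}\sum_r r\big(e^{\varphi_r(s)}-e^{-K}\big).$$
Then $1\le g(s)\le1+1/K$ and $\pi(s)\ge0$. For the edge weights $w(c,s)=g(s)d(c,s)+\pi(s)$, every fractional matching $y$ satisfies $L(y,\varphi)=w(y)-\pi(S)$.

**Lemma 4.2 (augmenting paths).** *For every possible outcome $M$, there are numbers $\gamma_c\ge0$ with $\sum_{c\in Z}\gamma_c\le\delta$, and vertex-disjoint paths*
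$$c=c_0,s_1,c_1,\dots,c_{k-1},s_k\qquad(c\in Z)$$
*with $c_is_i\in M$ for $1\le i<k$ and $s_k\in F$, such that*
$$d(c,s_1)+\pi(s_1)\le\gamma_c,\qquad d(c,s_b)\le\gamma_c+3\sum_{i<b}\ell_M(s_i)\quad(1\le b\le k).$$

*Proof.* The matching $x$ minimizes the affine function $L(\cdot,\varphi)$ and is the mean of $M$. So every possible $M$ is an anchored matching of $C$ of minimum $w$-weight, and $L(M,\varphi)=\Psi(C)$.

Let $M'$ be an anchored matching of $C\cup Z$ of minimum $w$-weight. By integrality of the matching polytope, $L(M',\varphi)\le\Psi(C\cup Z)$. Hence $w(M')-w(M)\le\delta$.

The symmetric difference $M\triangle M'$ contains one path from each $c\in Z$ to a server in $F$. Let $\gamma_c$ be its net weight, counting edges of $M'$ positively and edges of $M$ negatively. Switching $M$ along any other component gives an anchored matching of $C$, so those components have nonnegative net weight. Thus $\sum_c\gamma_c\le\delta$.

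Switching $M$ along the part of a path from $s_b$ onward also gives an anchored matching of $C$. That part therefore has nonnegative net weight, and
$$\gamma_c\ge\sum_{i\le b}w(c_{i-1},s_i)-\sum_{i<b}w(c_i,s_i)\ge\pi(s_b)+\sum_{i\le b}d(c_{i-1},s_i)-2\sum_{i<b}d(c_i,s_i).$$
The case $b=1$ gives the first inequality and $\gamma_c\ge0$. The triangle inequality along the path gives the second. ∎

For the next two lemmas, fix a scale $r\in\mathcal R$. Extend $\varphi_r$ to all points by
$$\varphi_r(u)=\min\Big\{0,\ \min_s\big(\varphi_r(s)+d(u,s)/r\big)\Big\}.$$
This preserves its range and Lipschitz constant. Let $p(u)=re^{\varphi_r(u)}$.

The new clients have small total price:
$$p(Z)\le eK^3G.\tag{1}$$
Indeed, take any outcome in Lemma 4.2. If $d(c,s_1)>r$, then $p(c)\le r\le\gamma_c$. Otherwise $p(c)\le e\,p(s_1)\le e(K^3\gamma_c+\Delta2^{-K})$. Summing over $c$ proves (1).

Partition $Z$ into the classes $Z_j=\{c\in Z:-j-1<\varphi_r(c)\le-j\}$ for $0\le j\le K$, and set $\lambda=48K^2$. The second lemma identifies the clients that lack nearby slack, and shows that little length enters the servers near them.

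**Lemma 4.3 (crowded clients).** *There are sets $Y\subseteq Z$ and $X_j\subseteq Z_j$ for $3\le j\le K$, not depending on the outcome $M$, with the following properties. Let $\sigma'$ equal $\sigma$ outside $N_r(Y)$ and zero on $N_r(Y)$. Then:*

*(a) $\sigma'(N_r(W))\ge\lambda|W|$ for all $W\subseteq Z\setminus Y$;*

*(b) $\sigma'(N_{Kr}(W))\ge\lambda|W|$ for all $W\subseteq Z_j\setminus X_j$;*

*(c) $\ell_x(N_r(X_j))=O(\lambda)\,p(Z)$.*

*Proof.* Choose $Y\subseteq Z$ to maximize $\lambda|Y|-\sigma(N_r(Y))$. Then choose $X_j\subseteq Z_j$ to maximize $\lambda|X_j|-\sigma'(N_{Kr}(X_j))$. Comparing with $Y\cup W$ and $X_j\cup W$ gives (a) and (b). Comparing $X_j$ with the empty set gives
$$\sigma'(N_{Kr}(X_j))\le\lambda|X_j|.\tag{2}$$

For $t>0$, let $Y_t=\{c\in Y:e\,p(c)>t\}$. If $s\in N_r(Y)$ has $p(s)>t$, then every client of $Y$ within distance $r$ of $s$ belongs to $Y_t$. Comparing $Y$ with $Y\setminus Y_t$ shows that these servers have total slack at most $\lambda|Y_t|$. Integrating over $t$ gives
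$$\sum_{s\in N_r(Y)}\sigma(s)p(s)\le e\lambda\,p(Z).\tag{3}$$

To prove (c), assume $X_j$ is nonempty and raise the prices near it:
$$\varphi'(s)=\max\{\varphi_r(s),\ 3-j-d(s,X_j)/r\}.$$
Since $j\ge3$, this is an admissible replacement for $\varphi_r$. On $N_r(X_j)$ we have $\varphi_r\le1-j$ and $\varphi'\ge2-j$. As $\varphi$ maximizes $L(x,\cdot)$,
$$\ell_x(N_r(X_j))\le\sum_s\ell_x(s)\big(\varphi'(s)-\varphi_r(s)\big)\le\sum_{s:\,\varphi'(s)>\varphi_r(s)}\sigma(s)\,re^{\varphi'(s)}.\tag{4}$$

Every server in the last sum lies in $N_{Kr}(X_j)$. It also satisfies $\varphi_r(s)\ge-j-1-d(s,X_j)/r=\varphi'(s)-4$ and $\varphi'(s)\le3-j$. Therefore
$$re^{\varphi'(s)}\le e^4p(s)\qquad\text{and}\qquad re^{\varphi'(s)}\le e^4\min_{c\in X_j}p(c).$$
Use the first bound and (3) for servers in $N_r(Y)$. Use the second bound and (2) for the others. The right side of (4) is then at most $e^4(e+1)\lambda\,p(Z)$. ∎

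The third lemma turns fractional slack into servers that are actually free. Let $F'=F\setminus N_r(Y)$.

**Lemma 4.4 (slack survives rounding).** *There is a nonnegative random variable $U$ with $\mathbb E\,U\le2me^{-\lambda/8}$ such that, for every outcome $M$,*
$$|W|\le U+\tfrac2\lambda\,|F'\cap N_r(W)|\qquad\text{for all }W\subseteq Z\setminus Y,\tag{5}$$
$$|W|\le U+\tfrac2\lambda\,|F'\cap N_{Kr}(W)|\qquad\text{for all }j\ge3\text{ and }W\subseteq Z_j\setminus X_j.\tag{6}$$

*Proof.* Consider one of the client sets $Z\setminus Y$ and $Z_j\setminus X_j$, together with its radius, $r$ or $Kr$ respectively. By Lemma 4.3 and the fractional form of Hall's theorem, there are fixed numbers $a_{cs}\ge0$, supported on pairs within that radius, with
$$\sum_sa_{cs}=\lambda,\qquad\sum_ca_{cs}\le\sigma'(s).$$

Call $c$ *unlucky* if $\sum_{s\in F}a_{cs}/\sigma(s)<\lambda/2$. By Proposition 2.3 this has probability at most $e^{-\lambda/8}$. Sum these expressions over the lucky clients of $W$. Only servers of $F'$ within the radius of $W$ contribute, and each contributes at most $1$.

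Let $U$ be the total number of unlucky clients over all the sets considered. Each client belongs to at most two of them, so the lemma follows. ∎

*Proof of Lemma 4.1.* Taking $\varphi\equiv-K$ and using $g\le1+1/K$, we see that every anchored fractional matching $y$ satisfies
$$\mathrm{cost}(y)\le\max_\varphi L(y,\varphi)\le(1+1/K)\,\mathrm{cost}(y).$$
Deleting a client from $y$ lowers $\ell_y$ and raises $\sigma_y$, so it cannot increase $L$. This proves Definition 3.1(a).

For part (b), first assign each $c\in Z$ to the endpoint of its path in Lemma 4.2. While some client has an unassigned server of $F$ strictly closer than its current server, move it there. When this process stops, call a client's distance to its server its *length*. Let $z(\rho)$ be the number of clients of length greater than $\rho$.

Fix $r\in\mathcal R$, and let $W$ be the set of clients of length greater than $3Kr$. Every server of $F\cap N_{3Kr}(W)$ is assigned, since otherwise the process would continue. We bound the crowded and uncrowded clients of $W$ separately.

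*Crowded clients.* Clients in $Z_0\cup Z_1\cup Z_2$ have $p(c)>re^{-3}$, so there are at most $e^3p(Z)/r$ of them.

For $c\in W\cap X_j$, the path of $c$ ends farther than $r$ from $c$. Apply Lemma 4.2 to its first server $s_b$ at distance greater than $r$. This gives
$$r\le\gamma_c+3\sum_{i<b}\ell_M(s_i),$$
where all the servers in the sum belong to $N_r(X_j)$.

Let $X$ be the union of $Z_0,Z_1,Z_2$ and all the sets $X_j$. The paths are disjoint and $\mathbb E\,\ell_M=\ell_x$. By (1) and Lemma 4.3(c),
$$r\,\mathbb E|W\cap X|\le e^3p(Z)+\delta+3\sum_{j=3}^K\ell_x(N_r(X_j))=O(K^6)\,G.\tag{7}$$

*Uncrowded clients.* Put $h(\rho)=|F'\cap N_\rho(W)|$. For $\rho\le3Kr$, every server counted by $h(\rho)$ is assigned. At most $z(r)$ of them are assigned to clients of length greater than $r$.

The other clients holding these servers lie outside $Y$, because their servers lie outside $N_r(Y)$. They also lie within distance $\rho+r$ of $W$. Applying (5) to them gives
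$$h(\rho)\le z(r)+U+\tfrac2\lambda\,h(\rho+2r).$$
Iterate this $K$ times from $\rho=Kr$. Since $2/\lambda\le1/2$ and $h(3Kr)\le m$,
$$h(Kr)\le2z(r)+2U+m2^{-K}.$$
Now apply (6) to $W\cap(Z_j\setminus X_j)$ for each $j\ge3$ and sum:
$$|W\setminus X|\le\frac{4K}{\lambda}\,z(r)+O(K)\big(U+m2^{-K}\big).\tag{8}$$

*Combining the scales.* We have $r(\mathbb E\,U+m2^{-K})=O(G)$ and $4K/\lambda=1/(12K)$. So (7) and (8) give
$$r\,\mathbb E\,z(3Kr)\le\frac{r\,\mathbb E\,z(r)}{12K}+O(K^6)\,G.\tag{9}$$

Let $T=\max_{r\in\mathcal R}r\,\mathbb E\,z(r)$. Let $r_0$ be the smallest scale, so that $mr_0\le2G$. Consider any $r'\in\mathcal R$.

- If $r'<3Kr_0$, then $r'z(r')\le6KG$.
- Otherwise choose $r\in\mathcal R$ with $3Kr\le r'<6Kr$. Then (9) gives $r'\,\mathbb E\,z(r')\le T/2+O(K^7)G$.

Hence $T=O(K^7)G$. All lengths are at most $\Delta$, so their sum is at most $mr_0+\sum_{r\in\mathcal R}r\,z(r)$. Its expectation is $O(K^8)G$, which proves Definition 3.1(b). ∎

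## 5 Applications of Stability to Online Matching

For the first two subsections, assume that we know a bound $B>0$ on the final optimum and a bound $m\le2n$ on the number of clients. Set
$$K=\lceil80\log\log n\rceil,\qquad H=\log^{32}n,\qquad\tau=HB/m.$$
Let $D$ be the least integer with $K^D\ge4\beta K$. Then $K^D\le4\beta K^2$ and $D=O(K/\log K)$.

Let $\mathcal A_D$ be the algorithm of Proposition 2.1, modified to quit whenever its cost would exceed $B/K$. By Markov's inequality, it is $B/(4\beta K)$-reliable in any metric.

### 5.1 A near-optimal matching for truncated distances

**Lemma 5.1 (truncated distances).** *There is an algorithm that maintains a matching $M^\circ$ whose cost in the metric $d\wedge\tau$ is always at most $\mathrm{OPT}_t+9B/K$. It makes $O(K^9Dm)$ reassignments in expectation. Moreover, it divides time into stretches within which it makes no reassignments, and the expected number of stretches is $O(\log^{21}n)$.*

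*Proof.* Work in $d\wedge\tau$. Put $B_i=B/K^i$, and for $0\le i<D$ define
$$\mathcal A_i=\mathrm{Phased}(B_i,B_{i+1},K;\mathcal A_{i+1}).$$
We run $\mathcal A_0$. Each $\mathcal A_i$ is $B_i$-reliable. Theorem 3.2 applies at every level, because
$$m\tau/B_D=HK^D\le\log^{40}n\le2^{K/2}.$$

The cost of $\mathcal A_1$ is at most $\sum_{i\ge1}2B_i+B/K\le5B/K$. Theorem 3.2 for $\mathcal A_0$ now gives the cost bound.

Consider a copy of $\mathcal A_i$ with $i<D$, and condition on the history at its creation. It stops when the input ends or when it or an ancestor quits. These algorithms quit only because the optimum of their own instance is too large. The sequence of clients accepted by this copy is therefore fixed by the conditioning, and Theorem 3.2 bounds its expected number of phases by $O(K^9)$.

A new phase reassigns only clients accepted by that copy, and each client is accepted by at most one copy at each level. Summing over the $D$ levels gives $O(K^9Dm)$ reassignments.

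Define the stretches to be the lifetimes of the copies of $\mathcal A_D$. No reassignment occurs within a stretch. Each copy at a higher level creates at most $K^{10}$ copies at the next level in expectation. The expected number of stretches is thus at most
$$K^{10D}\le(4\beta K^2)^{10}=O(\log^{21}n).$$
∎

### 5.2 Serving the distant clients

Call a client $c$ *far* if $d(c,M^\circ(c))\ge\tau$, and *near* otherwise. A far client contributes $\tau$ to the truncated cost. So at any time there are at most $2B/\tau=2m/H$ far clients.

**Lemma 5.2 (known bounds).** *There is an algorithm whose cost in the original metric is always at most $3\,\mathrm{OPT}_t+31B/K$, and which makes $O(K^9Dm)$ reassignments in expectation.*

*Proof.* Simulate the algorithm of Lemma 5.1. For each stretch, form an auxiliary instance on all the servers. Each far client appears unchanged. Each near client $c$ is replaced by a proxy located at, and anchored to, the server $M^\circ(c)$. Within a stretch, this instance only gains clients.

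Let $E_t\le\mathrm{OPT}_t+9B/K$ be the total length of the near edges of $M^\circ$. By the triangle inequality, the auxiliary optimum is at most $\mathrm{OPT}_t+E_t\le3B$.

At the beginning of each stretch, start a fresh copy of
$$\mathrm{Phased}\big(3B,\ B/(4\beta K),\ K';\ \mathcal A_D\big),\qquad K'=\lceil4\log n\rceil,$$
on the auxiliary instance, in the metric $d\wedge5B$. Its initial set consists of all current auxiliary clients. We give each real client the server assigned to it or to its proxy.

The auxiliary input is independent of this copy's random choices. Also $2^{K'/2}\ge n^2\ge20m\beta K$, so Theorem 3.2 applies. The auxiliary cost is at most
$$\mathrm{OPT}_t+E_t+12B/K'+B/K\le2\,\mathrm{OPT}_t+22B/K<5B.$$
In particular, none of its edges is truncated. Moving the proxies back to their clients adds at most $E_t$, which proves the cost bound.

Each stretch has $O(K'^8\beta K)=O(\log^{11}n)$ auxiliary phases in expectation. The expected total number of auxiliary phases is therefore $O(\log^{32}n)=O(H)$.

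Real reassignments occur only when an auxiliary phase begins. The new matching is anchored, so it gives every near client $c$ the server $M^\circ(c)$. A reassigned client must therefore fall in one of three cases.

1. It is far just before or just after the change. There are at most $4m/H$ such clients per phase, for an expected total of $O(m)$.
2. Its server in $M^\circ$ has changed. Lemma 5.1 bounds the total number of these events.
3. It arrived during the auxiliary phase that has just ended. This happens at most once per client.

Adding the three bounds completes the proof. ∎

### 5.3 Competitive guarantee

**Theorem 5.3 (main theorem for general metrics).** *There is a randomized algorithm for online metric matching with at most $n$ servers whose cost at every time $t$ is, with probability one, at most*
$$\Big(3+O\Big(\frac1{\log\log n}\Big)\Big)\mathrm{OPT}_t.$$
*Its amortized recourse is $O((\log\log n)^{10})$.*

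*Proof.* Maintain the nested sets $S_t$ of Proposition 2.2. While $\mathrm{OPT}_t=0$, match each arrival permanently, at cost zero, to the new server of $S_t$. Afterwards, let epoch $i\in\mathbb Z$ consist of the arrivals with $2^{i-1}<\mathrm{OPT}_t\le2^i$. Put $J=\lceil\log K\rceil$.

During epoch $i$, all epochs $j\le i-J$ are *frozen*. When an epoch consisting of clients $s+1,\dots,t$ becomes frozen, we match it optimally and permanently to $S_t\setminus S_s$. By Proposition 2.2, the total frozen cost is at most
$$\sum_{j\le i-J}2\cdot2^j\le4\cdot2^i/K.$$

Call the remaining clients of positive-optimum epochs *live*. Proposition 2.2 also shows that their optimum on the remaining servers is at most $\mathrm{OPT}_t+2^i/K$. Serve them using Lemma 5.2, with $B=2^{i+1}$ and with $m$ the least power of two that is at least their number. Whenever $i$ or $m$ changes, restart that algorithm, feed it all live clients, and adopt the resulting matching. The input of each run depends only on the arrival sequence.

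The total cost is at most $3\,\mathrm{OPT}_t+O(2^i/K)$. Since $\mathrm{OPT}_t>2^{i-1}$, this is the claimed ratio.

Each run causes $O(K^9Dm)$ reassignments in expectation, including those at its start. Within an epoch, the values of $m$ sum to at most a constant times the number of live clients. Each client is live in at most $J$ epochs and is frozen once. The expected recourse up to time $t$ is therefore $O(K^9DJt)=O(K^{10}t)$. ∎

## 6 Ratios below Three Require Large Recourse

**Theorem 6.1 (lower bound below three).** *Let $0<\varepsilon<1$, and let $n$ be sufficiently large in terms of $\varepsilon$. Every randomized algorithm that is $(3-\varepsilon)$-competitive on all instances with at most $n$ servers has amortized recourse $\Omega(\varepsilon^3\sqrt{\log n})$.*

*Proof.* Set $q=\lceil14/\varepsilon\rceil$. Suppose the amortized recourse is at most an integer $R\ge1$. Put $Q=(2R+1)q^2$ and $L_i=(5q^2)^i$.

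*The servers.* For $1\le i\le Q$, define the lattice simplices
$$X_i=\Big\{x\in\mathbb Z_{\ge0}^q:\sum_ax_a=L_i\Big\},\qquad Y_i=\Big\{y\in\mathbb Z_{\ge0}^q:\sum_ay_a=L_i+1\Big\}.$$
The space is $\prod_i(X_i\cup Y_i)$, with distance $d(u,v)=\max_i\|u_i-v_i\|_1$. There is one server at each point of $\prod_iY_i$. Their number $\nu$ satisfies
$$\log\nu\le q\sum_{i=1}^Q\log(L_i+2)=O(R^2q^6).\tag{10}$$

*The clients.* Draw $a_1,\dots,a_Q$ independently and uniformly from $\{1,\dots,q\}$. Let $P_i$ be the face of $Y_i$ on which coordinate $a_i$ vanishes. Then $Y_i$ is the disjoint union of $P_i$ and $X_i+e_{a_i}$, where $e_a$ denotes a unit vector. Also $|P_i|/|Y_i|=(q-1)/(L_i+q)\le q/L_i$.

Round $0$ presents the clients $\prod_iX_i$. For $i=1,\dots,Q$, round $i$ presents
$$Y_1\times\cdots\times Y_{i-1}\times P_i\times X_{i+1}\times\cdots\times X_Q$$
in lexicographic order. Round $i$ depends only on $a_i$, and its size is deterministic.

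Match a client of round $i$ by adding $e_{a_j}$ to its $j$th component for every $j>i$. This is a perfect matching: a server receives a client from the last round $i$ for which its $i$th component lies in $P_i$, or from round $0$ if there is no such round. Every edge has length at most $1$. Hence $\mathrm{OPT}_t\le\nu$ at all times.

For $i\ge0$, the number of clients arriving after round $i$ is at most
$$\nu\sum_{j>i}\frac q{L_j}\le\frac{\nu}{4qL_i}.\tag{11}$$
In particular, round $0$ has $\nu_0\ge(1-1/q)\nu$ clients. Each is at distance at least $1$ from every server.

*A quiet round.* All expectations below are over the $a_i$ and the algorithm's random choices. The algorithm inserts or deletes at most $(2R+1)\nu$ edges in expectation. So for some fixed round $i\ge1$, the matchings $M^-$ and $M$ just before and just after that round satisfy
$$\mathbb E\,|M\triangle M^-|\le\nu/q^2.\tag{12}$$

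For an edge $cs$, define its *displacement* as the vector $s_i-c_i\in\mathbb Z^q$. Let $f(cs)$ be coordinate $a_i$ of this vector. All perfect matchings have the same total displacement. For the one above, the total of $f$ equals the number of clients in rounds before $i$.

Extend $M$ arbitrarily to a perfect matching of all the clients. Each added edge has $f\le L_i+1$. By (11),
$$f(M)\ge\nu-\frac{\nu}{4q}-(L_i+1)\frac{\nu}{4qL_i}\ge\Big(1-\frac1q\Big)\nu.\tag{13}$$

Call an edge *short* if its length is at most $q$, and *long* otherwise. The displacement of each edge of $M^-$ has coordinate sum $1$. Moreover, $M^-$ is independent of the uniform index $a_i$. The short edges of $M^-$ therefore have expected total $f$-value at most $\nu/q$.

A short edge has $|f|\le q$. By (12), the short edges of $M$ have expected total $f$-value at most $2\nu/q$. Writing $M_{\rm long}$ for the long edges of $M$, we conclude from (13) that
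$$\mathbb E\,f(M_{\rm long})\ge(1-3/q)\,\nu.\tag{14}$$

*The cost.* Every displacement has coordinate sum $0$ or $1$, so every edge has length at least $2f-1$. At least $\nu_0-|M_{\rm long}|$ short edges have length at least $1$. Thus
$$\mathrm{cost}(M)\ge\nu_0-2|M_{\rm long}|+2f(M_{\rm long}).$$
Using $|M_{\rm long}|\le\mathrm{cost}(M)/q$ and (14), we obtain
$$\mathbb E\,\mathrm{cost}(M)\ge\frac{3-7/q}{1+2/q}\,\nu\ge\Big(3-\frac{13}q\Big)\nu>(3-\varepsilon)\,\nu.$$

The algorithm therefore fails to be $(3-\varepsilon)$-competitive on one of these inputs. By (10), the instance has at most $n$ servers when $R=\lfloor c\,\varepsilon^3\sqrt{\log n}\rfloor$ for a sufficiently small absolute constant $c>0$. ∎

**Remark 6.2.** The two theorems describe the same division of cost. In Lemma 5.2, a slowly changing matching costs about $\mathrm{OPT}$, and accommodating a few distant clients adds about $2\,\mathrm{OPT}$. In Theorem 6.1, the short edges cost about $\nu$ and cannot anticipate the next random shift. Correcting that shift with a few long edges adds about $2\nu$.

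## A Standard Facts Used in Section 2

**Anchors do not change the optimum.** Suppose a client $c$ with anchor $s$ is assigned to $s'\ne s$. If $s$ is free, move $c$ there. If another client $c'$ holds $s$, exchange their servers. This does not increase the cost, since $d(c',s')\le d(c',s)+d(c,s')$. Neither operation displaces a client from its own anchor, so repeating them gives an anchored optimal matching.

**Fewer clients than servers in Proposition 2.1.** The guarantee of [BBGN14] is usually stated for equally many clients and servers. Extend a shorter input by placing a client at each server left free by an optimal matching. This does not increase the optimum. The algorithm's cost on the original input is at most its cost on the extension.

**Free servers in Proposition 2.3.** The rounding of [GKPS06] preserves edge marginals and integral vertex degrees in a bipartite graph. It also makes the edges at any one vertex negatively correlated, both when selected and when omitted. This yields the Chernoff bounds for sums over those edges with weights in $[0,1]$.

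Add a dummy client joined to each server $s$ with weight $\sigma(s)$. Every server and every real client then has fractional degree one. After rounding, the real edges form a matching, and its free servers are exactly the neighbors of the dummy client. The lower-tail bound at that vertex is the stated inequality.
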